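# Orthogonal double covers by trees of polynomially bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** An orthogonal double cover of $K_n$ by an $n$-vertex tree $T$ is a family of $n$ copies of $T$ such that every edge of $K_n$ lies in exactly two of them and any two of them share exactly one edge. Gronau, Mullin, and Rosa conjectured in 1997 that such a cover exists unless $T$ is the path on four vertices. Earlier results for general trees require $n$ to be a power of two.

We prove the conjecture for all large $n$ and all trees of maximum degree at most $n^c$, where $c>0$ is an absolute constant. In particular, it holds for all large trees of bounded degree and for almost all trees. Our main result allows degrees up to $n^{1-\gamma}$, provided the tree has sufficiently many non-leaves.

## §1. Introduction

Packing problems for large trees have driven much of the recent work on graph decompositions. Ringel's conjecture asserts that $K_{2n+1}$ decomposes into copies of any tree with $n$ edges. For large $n$, it was proved first for trees of bounded degree [8], then for almost all trees [1], and finally for all trees [12, 16]. Much less is known about a companion problem in which the intersections of the copies are also prescribed.

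An *orthogonal double cover* (ODC) of $K_n$ by a graph $G$ is a family of $n$ copies of $G$ in $K_n$, called *pages*, such that every edge of $K_n$ lies in exactly two pages and any two pages share exactly one edge. These designs arose in work of Demetrovics, Füredi, and Katona [3] on databases and of Chung and West [2] on intersection numbers; see [6] for a survey. Every page has $n-1$ edges, so spanning trees are the natural candidates for $G$.

**Conjecture 1.1** (Gronau, Mullin, and Rosa [7]). *If $T$ is a tree on $n\ge 2$ vertices other than the path on four vertices, then $K_n$ has an ODC by $T$.*

Explicit constructions confirm this for small trees and for special families, such as certain trees of small diameter [6, 7, 14]. The closest general results use the observation that the translates of a rainbow tree in the Cayley colouring of $\mathbb Z_2^m$ have the required intersections. In this way, Montgomery, Pokrovskiy, and Sudakov [15] proved an approximate version for $n=2^m$ and trees on $n-o(n)$ vertices. Müyesser and Pokrovskiy [18] characterised the bounded degree trees that have a spanning rainbow copy in a large abelian group. This yields exact covers when $n=2^m$ and the tree meets their conditions.

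We need no assumption on the arithmetic of $n$.

**Theorem 1.2.** *There exist $c>0$ and $n_0$ such that $K_n$ has an ODC by every tree $T$ on $n\ge n_0$ vertices with $\Delta(T)\le n^c$.*

As far as we know, this is new even for the class of trees of maximum degree three. A random labelled tree has maximum degree $O(\log n)$ with high probability [17], so Conjecture 1.1 also holds for almost all trees.

Much larger degrees are harmless as long as the tree does not consist almost entirely of leaves. Theorem 1.2 is a consequence of the following main result.

**Theorem 1.3.** *For every $\gamma>0$, there exist $c>0$ and $n_0$ such that the following holds. If $T$ is a tree on $n\ge n_0$ vertices with $\Delta(T)\le n^{1-\gamma}$ and at least $n^{1-c}$ non-leaves, then $K_n$ has an ODC by $T$.*

We do not prove Conjecture 1.1 in full; Section 8 discusses the remaining trees. Theorems 1.2 and 1.3 are proved in Section 7.

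## §2. Proof sketch of Theorem 1.3

We use the rounding theorem with which Joos, Kühn, and Schülke [9] pack cycle factors into hypergraphs. They set aside a thin random reserve, round a fractional decomposition of the rest by a pseudorandom hypergraph matching, and join the resulting pieces through the reserve. Each of their absorbing blocks takes a number of vertices known in advance, so the shape of the final graph does not depend on what is absorbed. We apply their rounding theorem twice, first for a single tree and then for all pages at once.

In the first stage (Section 4), we remove from $T$ some leaves or some short paths, which we call *slots*. Like the blocks, they take a fixed number of vertices. We label the rest of $T$ with elements of $\mathbb Z_n$ so that its edges come in pairs of translates. The $n$ translates of this labelled graph form a partial ODC. Such labellings go back to [7]. The choice between leaves and paths follows Krivelevich [13], and our way of taking the tree apart is modelled on [15].

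Filling the slots of all pages then amounts to decomposing an auxiliary graph $\Gamma$ into copies of a fixed graph $H$. The cyclic symmetry of the first stage makes $\Gamma$ satisfy the divisibility conditions exactly. One would like to finish with Keevash's theorem on designs [10], as was done for other spanning packings in [5, 12]. However, $\Gamma$ is not typical. A vertex cannot be both present in and missing from the same page, so certain pairs of vertices of $\Gamma$ have no common neighbour.

The second stage (Section 5) overcomes this. From a fractional $H$-decomposition of $\Gamma$ we split off boundedly many random subgraphs that contain no such pair. We round the remaining fractional decomposition and cover its leftover using these subgraphs. We then exchange a few edges between the subgraphs until Keevash's theorem applies to each of them.

In the third stage (Section 6), we translate the decomposition of $\Gamma$ back into an ODC.

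## §3. Preliminaries

### 3.1. Notation

For $z\in\mathbb Z_n$, let $\|z\|$ be its distance from $0$ on the $n$-cycle. Set $N=\{1,\dots,\lfloor (n-1)/2\rfloor\}$. The *length* of an edge $\{y,y'\}\subseteq\mathbb Z_n$ is $\|y-y'\|$. We write $x=y\pm z$ for $|x-y|\le z$.

Constants in $O(\cdot)$ depend only on $\gamma$ and on a fixed graph $H$. For $x,y\in(0,1]$, we write $x\lll y$ if $x\le (y/2)^C$, where $C=C(\gamma,H)$ is large enough for the subsequent statements.

In a rooted tree, a path is *downward* if each vertex is the parent of the next one. In an edge-weighted hypergraph, the weight of a vertex or of a pair of vertices is the total weight of the edges containing it.

### 3.2. Concentration inequalities

**Lemma 3.1** (McDiarmid's inequality). *Suppose $Z$ is a function of independent random variables, and changing the $i$-th variable changes $Z$ by at most $c_i$. Then $\mathbb P[|Z-\mathbb EZ|\ge\mu]\le 2\exp(-2\mu^2/\sum_i c_i^2)$.*

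In particular, suppose we have polynomially many counts, each depending on $O(n)$ variables with $c_i=O(1)$. Then with high probability all of them are within $n^{2/3}/2$ of their expectations.

### 3.3. Matchings in hypergraphs

The following rounding theorem was derived in [9] from a result of Ehard, Glock, and Joos [4].

**Theorem 3.2** ([9, Corollary 3.6]). *Let $r\ge2$, $\delta>0$, $\nu=\delta/(200(r+1)^2)$, and let $M$ be sufficiently large. Suppose an $r$-graph has edge weights $\omega\in[1/M,1]$ of total at most $\exp(M^{\nu^2})$, every vertex has weight at most $1$, and every pair has weight at most $M^{-\delta}$. Let $\mathcal E$ be a family of at most $\exp(M^{\nu^2})$ edge sets, each of weight at least $M^\delta$. Then there is a matching $\mathcal M$ with $|\mathcal M\cap E|=(1\pm M^{-\nu})\,\omega(E)$ for all $E\in\mathcal E$.*

**Corollary 3.3.** *For all $r\ge 2$ and $\gamma'\in(0,1/2]$, there is $\xi>0$ such that the following holds for large $n$. Suppose an $r$-graph with at most $n^{2r}$ edges has non-negative edge weights $\omega$, every vertex has weight at most $1$, and every pair has weight at most $n^{-\gamma'}$. Let $\mathcal E$ be a family of at most $n^2$ edge sets, each of weight at most $n$. Then there is a matching $\mathcal M$ with $|\mathcal M\cap E|\ge\omega(E)-n^{1-\xi}$ for all $E\in\mathcal E$.*

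*Proof.* Set $M=n^{2r}$ and $\delta=\gamma'/(2r)$. Delete all edges of weight less than $1/M$, which loses weight at most $1$ in total. Ignore the sets of remaining weight less than $n^{\gamma'}$, and apply Theorem 3.2. ∎

### 3.4. Partite decompositions

Let $H$ be a graph on $[q]$ without isolated vertices, and set $h=2^{50q^3}$. An *$H$-blow-up* is a graph with parts $V_x$, $x\in[q]$, in which every edge joins $V_x$ and $V_y$ for some $xy\in E(H)$. We call $xy$ the *type* of that edge and write $d_{xy}$ for the density between $V_x$ and $V_y$. A *copy of $H$* always has the vertex $x$ in $V_x$ for each $x$. An *$H$-decomposition* is a partition of the edges into copies of $H$.

The blow-up is *balanced* if all types have the same number of edges and every $v\in V_x$ has the same degree in all types containing $x$. It is *$\eta$-typical* if, for every $x$, any $\ell\le h^q$ distinct vertices $v_i\in V_{y_i}$ with $y_i\in N_H(x)$ have $(1\pm\ell\eta)|V_x|\prod_i d_{xy_i}$ common neighbours in $V_x$.

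We use the graph case of a theorem of Keevash.

**Theorem 3.4** ([10, Theorem 1.7], as stated in [11, Theorem 2.4]). *For every $q$, there are $c_0,\delta_0>0$ such that the following holds for large $n$. Suppose a balanced $\eta$-typical $H$-blow-up has parts of sizes between $n/h$ and $n$, and all its densities exceed $d$. If $d>2n^{-\delta_0}$ and $\eta<c_0d^{h^{30q}}$, then it has an $H$-decomposition.*

Now orient the edges of $H$, and let $\mathbf S=(S_e)_{e\in E(H)}$ be a family of subsets of $\mathbb Z_n$. The *cyclic blow-up* $\Gamma(\mathbf S)$ has parts $V_x=\{x\}\times\mathbb Z_n$. For each oriented edge $e=xy$, it joins $(x,u)$ to $(y,v)$ if $v-u\in S_e$. It is balanced if the sets $S_e$ have equal sizes.

We call $u$ the *position* of $(x,u)$. A set of vertices is *scattered* if the positions of any two of its vertices are at distance at least $2$. A *progression* is a subset of one part with positions $u,u+2,\dots,u+2\ell$, where $2\ell<n$.

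We say that $\Gamma(\mathbf S)$ is *$(p,\varepsilon)$-uniform* if the following holds. For every $x$, every progression $I\subseteq V_x$, and every scattered set $A\subseteq\bigcup_{y\in N_H(x)}V_y$ with $|A|\le h^q$, the vertices of $A$ have $p^{|A|}|I|\pm\varepsilon n$ common neighbours in $I$.

## §4. Approximate covers from labellings

Throughout this section, $s$ is a positive multiple of $6$ and $T$ is an $n$-vertex tree with at least $100s$ non-leaves. Fix a subtree $T_1$ consisting of non-leaves of $T$, with three vertices if $n$ is odd and four if $n$ is even. Root $T$ at a vertex with at least two neighbours in $T_1$.

### 4.1. Slots and labellings

**Lemma 4.1.** *The tree $T$ contains either $s$ leaves whose parents are distinct and lie outside $T_1$, or $s$ disjoint four-vertex paths outside $T_1$ all of whose vertices have degree two in $T$.*

*Proof.* Let $\lambda=s+4$. We may assume that fewer than $\lambda$ vertices are adjacent to leaves. Then the tree $T'$ formed by the non-leaves has fewer than $\lambda$ leaves, and hence fewer than $\lambda$ vertices of degree at least three. Delete from $T'$ the latter vertices and all vertices adjacent to leaves of $T$. What remains is a union of fewer than $2\lambda$ paths whose vertices have degree two in $T$. They contain at least $(100s-8\lambda)/4\ge\lambda$ disjoint four-vertex paths, at most four of which meet $T_1$. ∎

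We call the two outcomes the *leaf case* and the *path case*, and the chosen leaves or paths *slots*. We define a rooted tree $T^*$ with $s$ *special* vertices.

- In the leaf case, delete the slots and call their parents special.
- In the path case, contract each slot to a special vertex.

All other vertices are *ordinary*. Set $o(x)=1$ if we are in the path case and $x$ is special, and $o(x)=0$ otherwise.

Given $f\colon V(T^*)\to\mathbb Z_n$, put $f^+(x)=f(x)+o(x)$. The vertex $x$ *occupies* the labels $f(x)$ and $f^+(x)$. The edge from a parent $x$ to its child $x'$ is *drawn* as $\{f^+(x),f(x')\}$. Thus in the path case, $f(x)$ and $f(x)+1$ are the labels of the upper and the lower end of the slot.

A *good labelling* is such a map together with a pairing of the edges, with the following properties.

- Different vertices occupy disjoint sets of labels.
- All edges are paired, except that for even $n$ one edge is unpaired and has length $n/2$.
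- The two edges of each pair are drawn as translates $e$ and $e+\delta$. We call $\|\delta\|$ the *shift* of the pair.
- The lengths of the pairs are distinct elements of $N$, and so are their shifts.

The elements of $N$ that do not occur as lengths or shifts are the *unused* lengths or shifts.

Next we define $H$, which has *page vertices* and *point vertices*.

- In the leaf case, $H$ is the complete graph on the page vertices $\mathsf i_1,\mathsf i_2$ and the point vertices $\mathsf u,\mathsf w$. We set $k=s/2$.
- In the path case, the point vertices $\mathsf u,\mathsf w_1,\mathsf w_2,\mathsf w_3$ form a clique. There are six page vertices $\mathsf i_{ab}$ with $a\ne b\in[3]$. For $\{a,b,c\}=[3]$, the vertex $\mathsf i_{ab}$ is joined to $\mathsf u,\mathsf w_a,\mathsf w_b,\mathsf i_{ba},\mathsf i_{ac},\mathsf i_{cb}$. We set $k=s/6$.

The edges of $H$ fall into five classes. They are oriented as shown, and arbitrarily where no arrow is given.

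| class | ends | number in leaf case | number in path case |
|---|---|---|---|
| slot | page $\to\mathsf u$ | 2 | 6 |
| free | page $\to\mathsf w$, or page $\to\mathsf w_a$ | 2 | 12 |
| shift | two page vertices | 1 | 9 |
| single | $\mathsf u\mathsf w$, or $\mathsf w_a\mathsf w_b$ | 1 | 3 |
| double | $\mathsf u\to\mathsf w_a$ | 0 | 3 |

We use the same names for the corresponding sets $S_e$. A family $\mathbf S$ of $k$-element sets *fits* a good labelling $f$ if the following holds.

- **(F1)** The slot sets partition $\{f(x): x\text{ special}\}$.
- **(F2)** The free sets partition the set of unoccupied labels.
- **(F3)** The numbers $\|z\|$, with $z$ running through the shift sets, list every unused shift exactly once.
- **(F4)** The numbers $\|z\|$ for $z$ in the single and double sets, together with the numbers $\|z-1\|$ for $z$ in the double sets, list every unused length exactly once.

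The sizes agree for every good labelling. In the leaf case there are $2k$ unoccupied labels, $k$ unused lengths and $k$ unused shifts. In the path case these numbers are $12k$, $9k$ and $9k$.

**Proposition 4.2.** *Let $\gamma\in(0,1/3]$ and $p=k/n$. Suppose $1/n\lll\varepsilon\lll p$ and $\Delta(T)\le n^{1-\gamma}$. Then $T^*$ has a good labelling and a fitting family $\mathbf S$ such that no $S_e$ meets $\{-1,0,1\}$ and $\Gamma(\mathbf S)$ is $(p,\varepsilon)$-uniform.*

For the remainder of the section, fix $\beta$ with $1/n\lll\beta\lll\varepsilon$ such that $\beta n$ is an integer.

### 4.2. Splitting the tree

**Lemma 4.3.** *The vertices of $T^*$ can be partitioned into*

- *a set $V_0\supseteq V(T_1)$ of size $O(\sqrt\beta n)$;*
- *two childless* spare *vertices whose parents lie in $V_0$;*
- *the interiors of $O(\sqrt\beta n)$ disjoint* connectors, *which are downward paths with six edges and lower end in $V_0$;*
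- batches *$B_1,\dots,B_t$ of size $2\beta n$, each consisting only of special or only of ordinary vertices.*

*Every non-root vertex of $V_0$ has its parent in $V_0$ or is the lower end of a connector. Moreover, for some $t_0$, the parent of every vertex outside $V_0$ precedes it in the order*
$$V_0,\quad B_1,\dots,B_{t_0},\quad\text{spare vertices and connector interiors},\quad B_{t_0+1},\dots,B_t,$$
*where each connector is read downwards.*

*Proof.* The root has at least two children, so $T^*$ has two childless vertices. They lie outside $T_1$. Remove them as the spare vertices, and *protect* their parents and the vertices of $T_1$.

As long as there are $2\beta n$ unprotected childless vertices that are all special or all ordinary, remove them as a batch. The remaining tree has $O(\beta n)$ childless vertices. Hence only $O(\beta n)$ of its vertices are protected or have a number of children other than one. Its other vertices form $O(\beta n)$ downward paths.

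Let $m=\lceil\beta^{-1/2}\rceil$. Cut as many disjoint segments $v_1\dots v_m$ as possible from these paths, which misses $O(m\beta n)$ vertices. In each segment, declare $v_{m-6}\dots v_m$ a connector and remove its interior. Then continue to remove batches as before, but only from the pendant paths $v_1\dots v_{m-6}$. When this stops, fewer than $4\beta n$ of these paths are non-empty.

The set $V_0$ of remaining vertices has size $O(m\beta n+n/m)=O(\sqrt\beta n)$. Number the batches in reverse order of removal. ∎

### 4.3. Random labels, lengths and shifts

We construct subsets $S_e$ for $e\in E(H)$ and $Y_j,Y_j',D_j,R_j$ for $j\in[t]$ of $\mathbb Z_n$. The sets with index $j$ will supply the labels, lengths and shifts for $B_j$. We use three independent experiments.

*Shifts.* Each $z\in N$ independently puts one of $z,-z$ into one shift set or one set $R_j$, or does nothing. Each option involving a shift set has probability $p$, and each option involving an $R_j$ has probability $\beta$.

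*Lengths.* In the leaf case, we do the same with the single set and the sets $D_j$. In the path case, each $z\in N$ first receives at most one mark, independently of the others.

- For each single edge $e$ and each sign, the mark $(e,\pm)$ has probability $p$. It puts $\pm z$ into $S_e$.
- For each double edge $e$ and each sign, the mark $\mathrm{open}(e,\pm)$ has probability $2p$.
- The mark $\mathrm{close}$ has probability $1/2$.

If $z$ has the mark $\mathrm{open}(e,\pm)$ and $z+1$ has the mark $\mathrm{close}$, then both are *taken*. We put $z+1$ into $S_e$ if the sign is $+$, and $-z$ if it is $-$. In both cases the new element $x$ satisfies $\{\|x\|,\|x-1\|\}=\{z,z+1\}$.

Every $z$ that is neither taken nor marked with a single edge makes a further independent choice. It puts one of $z,-z$ into one $D_j$, or does nothing, in such a way that each option involving a $D_j$ has unconditional probability $\beta$.

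*Labels.* In the leaf case, each $y\in\mathbb Z_n$ independently joins at most one set. It joins each free set with probability $p$, and each $Y_j$ and each $Y_j'$ with probability $\beta$. In the path case, each $y$ first receives at most one mark, independently of the others.

- For each free edge $e$, the mark $e$ has probability $p$. It puts $y$ into $S_e$.
- For each $Y\in\{Y_j,Y'_j\}$ with $B_j$ special, the mark $\mathrm{open}(Y)$ has probability $2\beta$.
- The mark $\mathrm{close}$ has probability $1/2$.

If $y$ has the mark $\mathrm{open}(Y)$ and $y+1$ has the mark $\mathrm{close}$, then both are taken and $y$ joins $Y$. Every label that is neither taken nor in a free set makes a further independent choice. It joins at most one of the sets $Y_j,Y_j'$ with $B_j$ ordinary, each with unconditional probability $\beta$.

In both cases, every element of $Y_j\cup Y_j'$ with $B_j$ special finally joins a uniformly random slot set.

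These probabilities are feasible. Indeed, $s\le n/100$, the tree $T^*$ has at least $2t\beta n$ edges, and the vertices of the batches need at most $n-2k$ labels in the leaf case and at most $n-12k$ in the path case.

Fix one free set $U^\circ$. Let $D^\circ\subseteq N$ and $R^\circ\subseteq N$ consist of the numbers $\|z\|$ with $z$ in one fixed single set and one fixed shift set, respectively. These three sets form our *reserve*.

**Lemma 4.4.** *With high probability, the following statements hold.*

**(R1)** *Every $S_e$ has $k\pm O(\sqrt\beta n)$ elements, and the cyclic blow-up of these sets is $(p,\varepsilon/2)$-uniform.*

**(R2)** *Fix $j$ and consider $r\le7$ conditions of the form $\pm z+a\in Z$ with $Z\in\{Y_j,Y_j',D_j,R_j\}$. Suppose any two conditions on the same set have the same sign of $z$ and constants $a$ at distance more than $2$. Suppose also that conditions on $Y_j$ and on $Y_j'$ have opposite signs. Then $\beta^rn\pm n^{2/3}$ elements $z\in\mathbb Z_n$ satisfy all the conditions.*

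**(R3)** *Consider at most ten forms $a+\lambda z$ with $\lambda\in\{-1,1,2\}$, each declared to be a label, a length or a shift. Suppose no two label forms are identical, and no two length forms or two shift forms are identical up to sign. Then at least $p^{10}n/3$ integers $z\in[n]$ of each parity have the following property: the labels are distinct elements of $U^\circ$, the norms $\|\cdot\|$ of the lengths are distinct elements of $D^\circ$, and the norms of the shifts are distinct elements of $R^\circ$.*

*Proof.* There are polynomially many counts, and each random choice affects each count by $O(1)$. By Lemma 3.1, it suffices to compute expectations.

For (R1), all but $O(\sqrt\beta n)$ special vertices lie in batches. So, apart from $O(1)$ values of $x$, the event $x\in S_e$ has probability $p\pm O(\sqrt\beta)$. It depends only on the following choices in the relevant experiment:

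- those at $x$, if $e$ is free;
- those at $x$ and $x+1$, if $e$ is a slot edge;
- those at $\|x\|$, if $e$ is a single or shift edge;
- those at $\|x\|$ and $\|x-1\|$, if $e$ is double.

Let $A$ be scattered, and consider the events that a vertex at position $z$ is adjacent to the individual vertices of $A$. For all but $O(1)$ values of $z$, these events depend on disjoint sets of choices, and so they are independent. This gives (R1).

Membership in $Y_j,Y_j',D_j$ or $R_j$ depends only on the choices at the element concerned (or its norm) and at the two neighbours. Hence the conditions in (R2) are independent and have probability $\beta$ each, for all but $O(1)$ values of $z$.

Finally, distinct elements belong to the reserve independently, each with probability at least $p$. Two forms of the same kind in (R3) yield the same element for only $O(1)$ values of $z$. This gives (R3). ∎

From now on, fix sets satisfying (R1)–(R3).

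### 4.4. Labelling the tree

Suppose $x$ and $x'$ are unlabelled and their parents have $f^+$-values $u$ and $u'$. For $d\in\mathbb Z_n$, we may set
$$f(x)=y=u+d\qquad\text{and}\qquad f(x')=y'=u'-d.\tag{4.1}$$
The two new edges then form a pair of length $\|d\|$ and shift $\|\delta\|$, where $\delta=u'-u-d$.

**Lemma 4.5.** *Suppose the parents of all vertices in $B_j$ have been labelled and occupy disjoint sets. Then $B_j$ can be split into $\beta n$ pairs such that all but $\beta^2n$ of them can be labelled as in (4.1) with $y\in Y_j$, $y'\in Y_j'$, $d\in D_j$ and $\delta\in R_j$, using no element of these four sets twice.*

*Proof.* Split $B_j$ uniformly at random into ordered pairs. Each pair has associated values $u,u'$. Say that two pairs, possibly equal, *clash* if their values of one of
$$u,\qquad u',\qquad u+u',\qquad u'-u$$
are at distance at most $2$. Every value of $u$ belongs to at most $n^{1-\gamma}$ vertices of $B_j$. Conditioning on three of the four vertices involved, we see that two distinct pairs clash with probability $O(n^{-\gamma}/\beta)$. So we can fix a set $P$ of pairs with $O(n^{2-\gamma})$ clashes.

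Consider the $5$-partite $5$-graph with parts $P,Y_j,Y_j',D_j,R_j$ whose edges are the tuples $(\pi,y,y',d,\delta)$ arising from (4.1). Let $\Lambda=\beta^4n$. By (R2), every $\pi\in P$ has degree $\Lambda\pm n^{2/3}$, and each other part $Z$ has size $\beta n\pm n^{2/3}$.

Given $\pi$ and the coordinate $z\in Z$ of an edge, the other three coordinates have the form $\pm z+a$. Here $\pm a$ is one of the four displayed values, and $y$ and $y'$ have opposite signs of $z$. Thus, for two pairs that do not clash, (R2) with $r=7$ shows that $\beta^7n\pm n^{2/3}$ elements of $Z$ lie in an edge with each of them. It follows that
$$\sum_{z\in Z}\deg(z)=\beta^5n^2\pm n^{5/3}\qquad\text{and}\qquad\sum_{z\in Z}\deg(z)^2\le\beta^9n^3+O(n^{3-\gamma}).$$
Consequently, $\sum_{z\in Z}(\deg(z)-\Lambda)^2=O(n^{3-\gamma})$. So only $O(n^{1-\gamma/3})$ vertices have degree greater than $\Lambda+n^{1-\gamma/3}$.

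Delete the $O(n^{2-\gamma/3})$ edges containing such a vertex, and give every other edge the weight $1/(\Lambda+n^{1-\gamma/3})$. Every vertex now has weight at most $1$, and the total weight is at least $\beta n-n^{1-\gamma/4}$.

An edge is determined by $\pi$ and any other coordinate. Moreover, any two of $y,y',d,\delta$ determine one of the four displayed values. Pairs sharing such a value clash with each other, so there are $O(n^{1-\gamma/2})$ of them. Hence any two vertices have joint weight at most $n^{-\gamma/3}$. Corollary 3.3, applied to the set of all edges, yields a matching of size at least $\beta n-\beta^2n$. ∎

*Proof of Proposition 4.2.* Give the root the label $0$, and give two of its children in $T_1$ the labels $-1$ and $1$. These two edges form a pair of length $1$ and shift $1$. If $n$ is even, label the fourth vertex of $T_1$ so that the edge to its parent has length $n/2$. Since $e(T^*)\equiv n-1\pmod 2$, an even number of edges remain.

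Apart from Lemma 4.5, we use three *greedy steps*. Each depends on a parameter $z$, and all newly occupied labels, new lengths and new shifts are to come from the reserve.

**(I)** Label two vertices with labelled parents as in (4.1), with $d=z$.

**(II)** Suppose the parent of $x$ has $f^+$-value $u$, and $x'$ is a child of $x$. Set $f(x)=u+z$ and $f(x')=u+2z+o(x)$. This gives a pair of length $\|z\|$ and shift $\|z+o(x)\|$.

**(III)** Suppose $x_0x_1x_2x_3x_4$ is a downward path in which only $x_0$ and $x_4$ are labelled. Suppose also that
$$f(x_4)-f^+(x_0)-o(x_1)-o(x_2)-o(x_3)=2g\quad\text{for some $g$ with }\|g\|>3.\tag{4.2}$$
Apply (II) to $x_1,x_2$ with parameter $z$, and to $x_3,x_4$ with parameter $g-z$. By (4.2), this reproduces the given label of $x_4$.

In each step the new elements are given by forms as in (R3). For (III), the required distinctness of the forms follows from $\|g\|>3$. We shall perform $O(\sqrt\beta n)$ greedy steps, and each element used earlier rules out $O(1)$ values of $z$. Since $\beta\lll p$, (R3) shows that every step is possible. We may even prescribe the parity of $z$ and exclude $O(1)$ further values.

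We now follow the order in Lemma 4.3.

*The set $V_0$.* Give the lower ends of the connectors labels from the reserve, using (R3) for the forms $z$ and $z+1$. The number of unlabelled vertices in $V_0$ is then even, because the batches, the connectors and the two spare vertices account for an even number of edges. List these vertices so that parents precede children, and label them two at a time by (I) or (II).

*The batches.* When $B_j$ is due, apply Lemma 4.5. Discard the $O(1)$ labelled pairs that conflict with the labels, length or shift used for $T_1$. No other conflict arises. Indeed, the labels, lengths and shifts supplied to different batches and to the reserve are disjoint, and in the path case $y+1$ was taken together with $y$ for every special batch. Label the remaining pairs by (I). Over all batches, this takes $O(\beta n)$ greedy steps.

*The connectors and spare vertices.* List the first spare vertex, then the first two interior vertices of each connector in turn, and finally the second spare vertex. Label this list two vertices at a time by (I). Each such step labels the second interior vertex of at most one connector. Choose $z$ so that (4.2) holds for the last four edges of that connector. This prescribes the parity of $z$ if $n$ is even, and excludes at most $13$ values. Then complete every connector by (III).

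We obtain a good labelling, and it remains to adjust the sets $S_e$ so that they fit it. All but $O(\beta n)$ elements of the slot sets are labels of special vertices. All but $O(\sqrt\beta n)$ elements of the other sets $S_e$ correspond to unoccupied labels, unused lengths or unused shifts. Delete the exceptional elements, and trim each set to size at most $k$. By (R1), each set is now short by $O(\sqrt\beta n)$ elements.

First fill up the double sets with elements $z+1$ for which $z$ and $z+1$ are unused lengths in $D^\circ$. There are enough disjoint such pairs by (R3). If necessary, remove these lengths from the single set that defines $D^\circ$. Then distribute all remaining special labels, unoccupied labels, unused shifts and unused lengths among the slot, free, shift and single sets, respectively. Since the total sizes agree, we can make every set have size exactly $k$.

The new family fits the labelling. Each set has changed in $O(\sqrt\beta n)$ elements, so its cyclic blow-up is $(p,\varepsilon)$-uniform. The labels $-1,0,1$ belong to ordinary vertices, and the length $1$ and the shift $1$ are used. Hence no set meets $\{-1,0,1\}$. ∎

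## §5. Ingredients for absorption

The next result extends Theorem 3.4 to cyclic blow-ups in which vertices at nearby positions may have atypical common neighbourhoods.

**Proposition 5.1.** *Let $H$ be a fixed oriented graph on $[q]$ without isolated vertices, and suppose $1/n\lll\varepsilon\lll p$. Suppose the sets $S_e\subseteq\mathbb Z_n\setminus\{-1,0,1\}$ have equal sizes and $\Gamma=\Gamma(\mathbf S)$ is $(p,\varepsilon)$-uniform. Then $\Gamma$ has an $H$-decomposition.*

*Proof.* Note that $\Gamma$ is balanced and that the two ends of every edge form a scattered set.

**Step 1: a cover by scattered sets.** Cut $\mathbb Z_n$ into twelve consecutive arcs of almost equal length. In every third arc we build a *core*, as follows. Cut the arc into $2q$ almost equal subarcs. For each $x\in[q]$, take the vertices of $V_x$ at every second position of the $2x$-th subarc. Each of the four cores is scattered and meets every part in a progression of size at least $n/(50q)$.

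For each of the twelve arcs and each $x$, split the vertices of $V_x$ over this arc into two progressions. To each progression, add the three cores whose arcs are neither equal nor adjacent to this arc. This produces $J=24q$ scattered sets $W_1,\dots,W_J$ that cover $V(\Gamma)$. Any three of them contain a common core. Each set $W_{j,x}=W_j\cap V_x$ is a union of at most four disjoint progressions.

**Step 2: splitting the fractional decomposition.** Set
$$\sigma=\frac{(50q)^{-q}}{2J},\qquad \sigma_j=\sigma\prod_{x\in[q]}\frac n{|W_{j,x}|},\qquad \pi_{j,xy}=\frac{\sigma n^2}{|W_{j,x}||W_{j,y}|}.$$
Then $\sigma\le\pi_{j,xy}\le\sigma_j\le1/(2J)$.

We partition $\Gamma$ into $\Gamma_0,\Gamma_1,\dots,\Gamma_J$, treating the edges independently. An edge $g$ of type $xy$ joins $\Gamma_j$ with probability $\pi_{j,xy}$ for each $j$ with $g\subseteq W_j$. It joins $\Gamma_0$ with the remaining probability $r(g)\ge1/2$. By uniformity and Lemma 3.1, the following holds with high probability.

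> **(A)** Let $A$ be a scattered set of at most $h^q$ vertices $a\in V_{y(a)}$ with $y(a)\in N_H(x)$, and choose indices $j(a)$ with $a\in W_{j(a)}$. Let $I\subseteq V_x\cap\bigcap_aW_{j(a)}$ be a union of at most four disjoint progressions. Then $|I|\prod_a p\,\pi_{j(a),xy(a)}\pm5\varepsilon n$ vertices $z\in I$ satisfy $az\in\Gamma_{j(a)}$ for all $a\in A$.

Give each copy $F$ of $H$ in $\Gamma$ the non-negative weight
$$\omega(F)=\frac{1-\sum_{j:\,V(F)\subseteq W_j}\sigma_j}{p^{e(H)-1}n^{q-2}}.$$
Let $g$ be an edge of type $xy$. We count the copies containing $g$ by choosing their other vertices one at a time. Only $O(n^{q-3})$ choices are not scattered. So uniformity gives $(p^{e(H)-1}\pm O(\varepsilon))n^{q-2}$ copies in total. If $g\subseteq W_j$, then
$$p^{e(H)-1}\prod_{x'\ne x,y}|W_{j,x'}|\pm O(\varepsilon)n^{q-2}$$
of them lie in $W_j$. Since $\sigma_j\prod_{x'\neq x,y}(|W_{j,x'}|/n)=\pi_{j,xy}$, we obtain
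$$\sum_{F\ni g}\omega(F)=r(g)\pm\varepsilon^{1/2}.$$

For $F\subseteq\Gamma_0$, put $\omega'(F)=\omega(F)/\prod_{g\in E(F)}r(g)$. Conditional on $g\in\Gamma_0$, the sum $\sum_{F\ni g}\omega'(F)$ has expectation $1\pm2\varepsilon^{1/2}$. Each of the $O(n)$ edges meeting $g$ affects this sum by $O(p^{-e(H)}n^{-1})$. Every other edge affects it by $O(p^{-e(H)}n^{-2})$. By Lemma 3.1, we can fix a partition that satisfies (A) and
$$\sum_{F\ni g}\omega'(F)=1\pm3\varepsilon^{1/2}\qquad\text{for all }g\in\Gamma_0.\tag{5.1}$$

**Step 3: rounding.** Consider the hypergraph on $E(\Gamma_0)$ whose edges are the copies of $H$ in $\Gamma_0$, with weights $(1-3\varepsilon^{1/2})\omega'$. Its vertices have weight at most $1$. Two edges of $\Gamma_0$ lie in at most $n^{q-3}$ common copies, so pairs have weight at most $n^{-1/2}$.

Apply Corollary 3.3, where for each $v\in V(\Gamma)$ the family $\mathcal E$ contains the set of copies through $v$. By (5.1), this set has weight at least $1-6\varepsilon^{1/2}$ times the degree of $v$ in $\Gamma_0$ in any one type at $v$. We obtain edge-disjoint copies of $H$ that cover all of $\Gamma_0$ except for a graph $L$ with $\Delta(L)\le\varepsilon^{1/3}n$.

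In the remaining steps we remove edges from $\Gamma_1,\dots,\Gamma_J$ or move edges between them. Such edges are called *touched*. Each operation will be described by a *request*, which specifies a core $C$ and a scattered set of at most two *prescribed* vertices. It asks for at most $q$ new vertices of $C$ in specified parts, chosen one after another. Each new vertex is to be joined to specified earlier vertices $a$ by untouched edges of specified graphs $\Gamma_{j(a)}$, where $C\cup\{a\}\subseteq W_{j(a)}$. These edges then become touched.

> **(B)** Let $\varepsilon^{1/3}\le\lambda\le\varepsilon^{1/12}$, and suppose the touched edges have maximum degree $O(\lambda n)$. Consider $O(\lambda n^2)$ requests in which each vertex is prescribed $O(\lambda n)$ times. Then all requests can be met so that afterwards the touched edges have maximum degree $O(\lambda^{1/2}n)$.

To see this, meet the requests in turn, and never choose a vertex that has already been chosen $\lambda^{1/2}n$ times. This maintains the degree bound and excludes $O(\lambda^{1/2}n)$ vertices. Keeping the vertices of the request scattered and avoiding touched edges excludes $O(\lambda^{1/2}n)$ more. By (A), each new vertex has at least $(\sigma p)^qn/(50q)-5\varepsilon n$ candidates. As $\varepsilon\lll p$, a choice is always available.

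**Step 4: covering the leftover.** For each $uv\in L$, pick $j,j'$ with $u\in W_j$ and $v\in W_{j'}$, and a core in $W_j\cap W_{j'}$. Request a copy of $H$ through $uv$ whose other vertices lie in this core. Its other edges at $v$ are to come from $\Gamma_{j'}$, and all its remaining edges from $\Gamma_j$. Apply (B) with $\lambda=\varepsilon^{1/3}$ and remove these copies.

All remaining edges now lie in $\Gamma_1,\dots,\Gamma_J$, and we keep these names for the modified graphs. Their union is balanced, since it arises from $\Gamma$ by removing copies of $H$.

**Step 5: balancing.** By (A) and Step 4, every $v\in W_{j,x}$ has degree
$$\sigma pn^2/|W_{j,x}|\pm O(\varepsilon^{1/6}n)$$
in $\Gamma_j$, in each type containing $x$. Hence the numbers of edges of different types in $\Gamma_j$ differ by $O(\varepsilon^{1/6}n^2)$.

Fix a type $e_0$. For each $j\ge2$ and each type $e\ne e_0$, move edges of type $e$ between $\Gamma_j$ and $\Gamma_1$ until $\Gamma_j$ has equally many edges of types $e$ and $e_0$. We take these edges inside a core common to $W_1$ and $W_j$, using (B) with $\lambda=\varepsilon^{1/6}$. Since the union is balanced, $\Gamma_1$ now also has equally many edges of all types.

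It remains to equalise the degrees. For each $x$, fix a type $e_x\ni x$, and consider another type $e=xy$. For $v\in V_x$, let $t_j(v)$ be the degree of $v$ in $\Gamma_j$ in type $e$ minus its degree in $\Gamma_j$ in type $e_x$. Then $t_j(v)=0$ for $v\notin W_j$, and
$$|t_j(v)|=O(\varepsilon^{1/12}n),\qquad\sum_jt_j(v)=0,\qquad\sum_vt_j(v)=0.$$

Let $u,u'\in V_x\cap W_j\cap W_{j'}$ be distinct. A *$(j,j',u,u')$-switch* takes a vertex $z\in V_y$ in a core common to $W_j$ and $W_{j'}$, with $uz\in\Gamma_j$ and $u'z\in\Gamma_{j'}$, and exchanges these two edges. It decreases $t_j(u)$ and $t_{j'}(u')$ by one, and increases $t_{j'}(u)$ and $t_j(u')$ by one. The degrees of all other vertices, including $z$, stay the same in every graph and type. Since $W_j$ is scattered, a switch is a request with prescribed vertices $u,u'$. We plan switches in two rounds.

- While some $u\notin W_1$ has $t_j(u)>0>t_{j'}(u)$, plan a $(j,j',u,u')$-s\kern0pt witch. Here $u'\in V_x$ lies in a core common to $W_1,W_j,W_{j'}$ and has so far been used least often in that core. Afterwards every $t_j$ vanishes outside $W_1$, and still $|t_j(v)|=O(\varepsilon^{1/12}n)$.
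- For $j=2,\dots,J$, while $t_j(u)>0>t_j(u')$ for some $u,u'$, plan a $(j,1,u,u')$-switch. Afterwards $t_2=\dots=t_J=0$, and hence also $t_1=0$.

Do this for all $x$ and all $e\ni x$. Each vertex is prescribed $O(\varepsilon^{1/12}n)$ times, so (B) allows us to carry out all the switches. Now every $\Gamma_j$ is a balanced $H$-blow-up with parts $W_{j,x}$.

**Step 6: decomposing.** Each $\Gamma_j$ differs from its original version by a graph of maximum degree $O(\varepsilon^{1/24}n)$. So its densities are $p\pi_{j,xy}\pm O(\varepsilon^{1/24})$, which exceeds $\sigma p/2$. Every subset of $W_j$ is scattered, so (A) implies that $\Gamma_j$ is $\varepsilon^{1/25}$-typical. Its parts have sizes between $n/(50q)\ge n/h$ and $n$. As $1/n\lll\varepsilon\lll p$, Theorem 3.4 gives an $H$-decomposition of each $\Gamma_j$. Together with the copies from Steps 3 and 4, these decompose $\Gamma$. ∎

## §6. From blow-ups to trees

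We return to the setting of Section 4.1.

**Lemma 6.1.** *Suppose $\mathbf S$ fits a good labelling $f$ of $T^*$ and $\Gamma(\mathbf S)$ has an $H$-decomposition. Then $K_n$ has an ODC by $T$.*

*Proof.* Identify $V(K_n)$ with $\mathbb Z_n$. For $i\in\mathbb Z_n$, page $i$ starts as the drawing of $T^*$ translated by $i$. We construct a bijection between the edges of $K_n$ and the pairs of pages such that each edge lies in exactly the two pages of its pair. This is equivalent to the ODC property.

Consider a pair of edges of $T^*$ drawn as $e$ and $e+\delta$. Every edge of $K_n$ of the same length equals $e+i$ for a unique $i$, and it lies precisely in the pages $i$ and $i-\delta$. As $i$ varies, every pair of pages at distance $\|\delta\|$ occurs once. For even $n$, the unpaired edge similarly matches the edges of length $n/2$ with the pairs of pages at distance $n/2$. It remains to match the edges of unused length with the pairs of pages whose distance is an unused shift.

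Take a copy of $H$ in the decomposition, and denote the positions of its vertices by the corresponding italic letters.

*Leaf case.* By (F1), both pages $i_1$ and $i_2$ have a special vertex at $u$. In each of them, place the deleted leaf at $w$. We match the new edge $uw$ with the pair $\{i_1,i_2\}$.

*Path case.* By (F1), page $i_{ab}$ has a slot with upper end $u$ and lower end $u+1$. Fill it with the path $u,w_a,w_b,u+1$. For $\{a,b,c\}=[3]$,

- the edge $\{w_a,w_b\}$ is added to the pages $i_{ab}$ and $i_{ba}$;
- the edge $\{u,w_a\}$ is added to the pages $i_{ab}$ and $i_{ac}$;
- the edge $\{u+1,w_b\}$ is added to the pages $i_{ab}$ and $i_{cb}$.

This matches the nine new edges with the nine shift edges of the copy.

Do this for every copy in the decomposition. By (F1), each slot of each page corresponds to exactly one edge of $\Gamma(\mathbf S)$, so it is filled exactly once. By (F2), each page receives each of its missing vertices exactly once. Hence every page is now a spanning copy of $T$.

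By (F4), every edge of unused length is added by exactly one copy, and no other edge is added. By (F3), the shift edges of $\Gamma(\mathbf S)$ correspond bijectively to the pairs of pages whose distance is an unused shift. This completes the bijection. ∎

## §7. Proof of Theorem 1.3

*Proof of Theorem 1.3.* We may assume that $\gamma\le1/3$. Let $c>0$ be sufficiently small, let $n$ be large, and set $s=6\lfloor n^{1-c}/600\rfloor$. Then $T$ has at least $100s$ non-leaves, so Section 4.1 defines $T^*$, $H$ and $k$. We have $p=k/n\ge n^{-2c}$. There are only two possibilities for $H$, so for small $c$ we can choose $\varepsilon$ with $1/n\lll\varepsilon\lll p$.

Proposition 4.2 provides a good labelling and a fitting family $\mathbf S$. By Proposition 5.1, the graph $\Gamma(\mathbf S)$ has an $H$-decomposition. Lemma 6.1 turns it into an ODC of $K_n$ by $T$. ∎

*Proof of Theorem 1.2.* Let $c\le1/2$ be given by Theorem 1.3 for $\gamma=1/2$, and suppose $\Delta(T)\le n^c$. Since $\sum_v(d_T(v)-1)=n-2$, the tree has at least $(n-2)/(n^c-1)\ge n^{1-c}$ non-leaves. Hence Theorem 1.3 applies. ∎

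## §8. Concluding remarks

For large $n$, Conjecture 1.1 remains open for trees with a vertex of degree $n^{1-o(1)}$ and for trees with very few non-leaves. In the first case, the codegrees in Lemma 4.5 are too large. In the second, the slots make $\Gamma$ too sparse for Theorem 3.4. Trees with boundedly many non-leaves leave little room for random choices, and we expect that they require explicit constructions. Our constant $c$ is tiny and $n_0$ is huge, as both depend on Theorem 3.4.

Outside the slots, all our pages are translates of one another. It would be interesting to know whether every large tree of bounded degree has a fully cyclic ODC.

Finally, Proposition 5.1 holds for an arbitrary graph $H$. It may therefore be useful in other problems where a cyclic approximate solution has to be completed.

## References

1. P. Allen, J. Böttcher, D. Clemens, and A. Taraz, *Perfectly packing graphs with bounded degeneracy and many leaves*, Israel J. Math.
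2. M. S. Chung and D. B. West, *The $p$-intersection number of a complete bipartite graph and orthogonal double coverings of a clique*, Combinatorica 14 (1994).
3. J. Demetrovics, Z. Füredi, and G. O. H. Katona, *Minimum matrix representation of closure operations*, Discrete Appl. Math. 11 (1985).
4. S. Ehard, S. Glock, and F. Joos, *Pseudorandom hypergraph matchings*, Combin. Probab. Comput. 29 (2020).
5. S. Glock, F. Joos, J. Kim, D. Kühn, and D. Osthus, *Resolution of the Oberwolfach problem*, J. Eur. Math. Soc. 23 (2021).
6. H.-D. O. F. Gronau, M. Grüttmüller, S. Hartmann, U. Leck, and V. Leck, *On orthogonal double covers of graphs*, Des. Codes Cryptogr. 27 (2002).
7. H.-D. O. F. Gronau, R. C. Mullin, and A. Rosa, *Orthogonal double covers of complete graphs by trees*, Graphs Combin. 13 (1997).
8. F. Joos, J. Kim, D. Kühn, and D. Osthus, *Optimal packings of bounded degree trees*, J. Eur. Math. Soc. 21 (2019).
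9. F. Joos, M. Kühn, and B. Schülke, *Decomposing hypergraphs into cycle factors*, arXiv:2104.06333.
10. P. Keevash, *The existence of designs II*, arXiv:1802.05900.
11. P. Keevash, *Coloured and directed designs*, arXiv:1807.05770.
12. P. Keevash and K. Staden, *Ringel's tree packing conjecture in quasirandom graphs*, preprint (2020).
13. M. Krivelevich, *Embedding spanning trees in random graphs*, SIAM J. Discrete Math. 24 (2010).
14. U. Leck and V. Leck, *Orthogonal double covers of complete graphs by trees of small diameter*, Discrete Appl. Math. 95 (1999).
15. R. Montgomery, A. Pokrovskiy, and B. Sudakov, *Embedding rainbow trees with applications to graph labelling and decomposition*, J. Eur. Math. Soc. 22 (2020).
16. R. Montgomery, A. Pokrovskiy, and B. Sudakov, *A proof of Ringel's conjecture*, Geom. Funct. Anal. 31 (2021).
17. J. W. Moon, *On the maximum degree in a random tree*, Michigan Math. J. 15 (1968).
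18. A. Müyesser and A. Pokrovskiy, *On the Graham–Sloane harmonious labelling conjecture*, preprint (2025).
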